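\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eg}{\operatorname{eg}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title{NC Algorithms for Finding and Counting Perfect Matchings\\ in Shallow-Vortex-Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Eppstein and Vazirani gave NC algorithms for perfect matching in graph families that forbid a one-crossing minor, such as $K_{3,3}$ or $K_5$. They asked whether non-facial clique-sums, apices and vortices, the other ingredients of the graph structure theorem, can also be handled. We handle the first two, and with them every family that forbids a \emph{shallow-vortex minor}. Such minors include $K_6$ and $K_7$. In each of these families, the following problems are in NC:
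\begin{itemize}\itemsep 0pt
\item Finding a perfect matching, or one of minimum weight for polynomially bounded weights.
\item Counting the perfect matchings, or those of a prescribed total weight for polynomially bounded weights.
\end{itemize}
For counting, the range of families is best possible: in every other minor-closed family the problem is known to be \#P-complete. The search algorithm also allows arbitrary bipartite parts in the decomposition. Our main tool is a canonical \emph{core} of the graph, which can be found in NC without constructing any structural decomposition. For general graphs, where finding a perfect matching in NC remains open, we show that testing whether a given matching is maximum, and testing whether a graph has a unique perfect matching, are in NC.
\end{abstract}

\section{Introduction}

Perfect matchings can be found by fast randomized parallel algorithms~\cite{KUW,MVV}, and removing the randomness is one of the oldest problems of parallel computation. For bipartite graphs it was solved this year by Chatterjee, Ghosh, Gurjar, Raj and Thierauf~\cite{CGGRT}. For non-bipartite graphs, progress has come mainly from topology. Anari and Vazirani~\cite{AV1} and Sankowski~\cite{San} treated planar graphs, and the former also treated orientable surfaces of bounded genus. Eppstein and Vazirani~\cite{EV} then treated the $H$-minor-free graphs, for every $H$ that has a drawing with at most one crossing.

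The graphs in any proper minor-closed family are clique-sums of graphs embedded on surfaces, modified by apices and vortices. Forbidding a one-crossing graph leaves only planar and bounded-treewidth parts~\cite{RS}. Eppstein and Vazirani asked what happens when surface parts are glued along triangles that are not faces, and whether apices and vortices can be allowed. In this paper we allow everything except vortices.

Thilikos and Wiederrecht~\cite{TW} determined when vortices are unnecessary. The \emph{shallow vortex grid} of order $t$ is the Cartesian product of a cycle $u_1\dots u_{4t}$ with a $t$-vertex path, together with the edges $u_{4i+1}u_{4i+3}$ and $u_{4i+2}u_{4i+4}$, for $0\le i<t$, in the first copy of the cycle. A \emph{shallow-vortex minor} is a minor of one of these grids. Vortices can be avoided for the $H$-minor-free graphs exactly when $H$ is a shallow-vortex minor. This holds for every one-crossing graph and also for $K_7$, but not for $K_8$.

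We show that a minimum weight perfect matching, for polynomially bounded weights, can be found in NC in every family that forbids a shallow-vortex minor (Theorem~\ref{thm:search}). For complete forbidden minors, this advances the known range from $K_5$ to $K_7$. The same theorem permits bipartite parts of unrestricted structure, so it contains the matching theorems of \cite{EV} and, by using it as a subroutine, that of \cite{CGGRT}. We also count perfect matchings in NC in the shallow-vortex-minor-free families (Theorem~\ref{thm:count}). It follows that in every minor-closed family, counting is either in NC or \#P-complete.

We do not reach all minor-closed families, or all graphs. Our one step in that direction is an $\mathrm{AC}^1$ test for the existence of an augmenting path in an arbitrary graph (Theorem~\ref{thm:aug}). It places the recognition of graphs with a unique perfect matching in NC.

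\subsection{Technical ideas}

The main obstacle is the decomposition itself. The algorithm of~\cite{TW} constructs it sequentially. The parallel algorithm of~\cite{EV} splits the graph along a maximal laminar family of separators of size at most three. With apices, the relevant separators appear only after some vertices have been deleted, and these vertices differ from one part of the graph to another.

We use the structure theorem only to prove that a \emph{core} exists. A core consists of a bounded set of apices and a central subgraph on a surface, to which the remaining components, each at most half of the graph, attach at three or fewer vertices. There are polynomially many choices for the apices but exponentially many for the central subgraph. We show that, once the apices are chosen correctly, one explicitly defined central subgraph always works. This leads to a recursion of logarithmic depth, in which the components are solved in parallel and replaced by small mimicking networks.

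The test for augmenting paths uses a different idea. Repeated squaring fails for alternating paths, because two of them need not concatenate to a third. We repair it by quantifying, at the midpoint, over every vertex that could be the base of the blossom containing that midpoint.

\subsection{History and related results}

The best known deterministic parallel algorithm of polylogarithmic depth for general graphs is the quasi-NC algorithm of Svensson and Tarnawski~\cite{ST}, which builds on~\cite{FGT}. Anari and Vazirani~\cite{AV2} reduced the search problem to a weighted decision problem within any minor-closed family. We use their reduction for graphs on surfaces.

Counting on surfaces by Pfaffians is due to Galluccio and Loebl~\cite{GL} and to Tesler~\cite{Tes}; see~\cite{MSV} for parallel algorithms. Straub, Thierauf and Wagner~\cite{STW} and Curticapean~\cite{Cur} counted matchings in clique-sums by substituting planar gadgets, which go back to Valiant's matchgates~\cite{Val}. Curticapean and Xia~\cite{CX} proved that counting is hard for $K_8$-minor-free graphs.

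The work closest to ours is~\cite{TW}, which counts in sequential polynomial time for the same minor-closed families. Our way of combining subproblems, by enumerating how apices are matched and substituting gadgets, is a parallel form of the approach of~\cite{STW,Cur,TW}. Balancing the vertices and the terminals in turn is a standard device from treewidth algorithms (compare~\cite{Reed,EJT}). Lemma~\ref{lem:cross} is related to Grohe's analysis of crossing separations of order three~\cite{Gro}. Our condition on bipartite bags is the one used for bipartite treewidth in~\cite{JMST}.

Kozen, Vazirani and Vazirani~\cite{KVV} tested uniqueness of perfect matchings in NC for bipartite graphs. To our knowledge the general case has remained open; see~\cite{HMT,Ngu}.

\section{Weighted Mimicking Networks}

Unless stated otherwise, edge weights $w(e)$ are nonnegative rationals. We write
\[
Z(G)=\sum_{M}\prod_{e\in M}w(e),
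\]
where $M$ ranges over the perfect matchings of $G$. The graph with no vertices has $Z=1$. Graphs are simple; when a construction creates parallel edges, we merge them and add their weights.

\begin{definition}
A \emph{signature} on a set $N$ of terminals is a nonnegative function $f$ on the subsets of $N$, not identically zero, such that all sets $U$ with $f(U)\ne0$ have sizes of the same parity. A weighted graph $\Gamma$ containing $N$ \emph{mimics} $f$ with \emph{scale} $\lambda$ if $f(U)=\lambda\,Z(\Gamma-(N\setminus U))$ for all $U\subseteq N$.
\end{definition}

Networks of this kind for three terminals appear in~\cite{Val,STW,Cur,EV}. One construction covers all cases.

\begin{lemma}\label{lem:mimic}
Every signature on at most three terminals is mimicked by a graph with at most six vertices that can be drawn in a disc with the terminals on the boundary. If there is at most one terminal, this graph has no edges, or consists of one edge from the terminal to a new vertex.
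\end{lemma}

\begin{proof}
Choose $U_0$ with $f(U_0)\neq0$ and put $\lambda=f(U_0)$. For $v\in U_0$, create a vertex $v'$ and join it to $v$ by an edge of weight one. For $v\in N\setminus U_0$, let $v'=v$. For every two terminals $u,v$, add an edge $u'v'$ of weight $f(U_0\triangle\{u,v\})/\lambda$. The result is at most a triangle with pendant edges, so it has the required drawing.

A perfect matching of $\Gamma-(N\setminus U)$ must use $vv'$ for each $v\in U\cap U_0$. This leaves the vertices $v'$ with $v\in U\triangle U_0$. If there are zero or two of them, there is one completion, of weight $f(U)/\lambda$. Otherwise there is none, and $f(U)=0$ by parity.
\end{proof}

\section{Structural Decomposition}

We write $\eg(G)$ for the Euler genus of $G$, the least Euler genus of a surface, orientable or not, in which $G$ embeds. For fixed $k$, one can test whether $\eg(G)\le k$, and if so find such an embedding, in logarithmic space~\cite{EK}. In a tree decomposition, the \emph{torso} of a bag $X$ is obtained from $G[X]$ by turning the intersection of $X$ with each adjacent bag into a clique.

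\begin{definition}
Fix an integer $k$. A bag $X$ is a \emph{surface bag} if deleting some set $A\subseteq X$ of at most $k$ vertices from its torso leaves a graph of Euler genus at most $k$. It is a \emph{bipartite bag} if, for some $A\subseteq X$ with $|A|\le k$, the graph $G[X\setminus A]$ is bipartite and each adjacent bag contains at most one vertex of $X\setminus A$. Let $\cS_k$ be the family of graphs that have a tree decomposition into surface bags. Let $\cM_k\supseteq\cS_k$ be the family in which bags of both kinds may be mixed.
\end{definition}

Both families are closed under taking subgraphs, as one sees by restricting the bags.

\begin{theorem}[Thilikos and Wiederrecht~\cite{TW}]\label{thm:TW}
For every shallow-vortex minor $H$ there is a $k$ such that all $H$-minor-free graphs belong to $\cS_k$. The graph $K_7$ is a shallow-vortex minor. In any family containing all shallow-vortex minors, counting perfect matchings is \#P-complete.
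\end{theorem}

For the rest of this section, put $c=4k+9$, and fix a graph $G$ and a nonempty set $W$ of its vertices. A vertex set is \emph{light} if it contains at most half of the vertices of $W$, and \emph{heavy} otherwise. A set disjoint from a heavy set is light. A \emph{balanced separator} is a vertex set whose deletion leaves only light components. We use the standard fact that every tree decomposition has a bag that is a balanced separator.

\begin{definition}
Let $A$ and $B$ be disjoint vertex sets. The \emph{attachment} of a component of $G-A-B$ is its set of neighbors in $B$. The \emph{skeleton} $R(A,B)$ consists of $G[B]$ and, for each distinct attachment $N$, one new vertex $v_N$ adjacent to the vertices of $N$. Suppose that $|A|\le c$ and that $A\cup B$ is a balanced separator. Then $(A,B)$ is
\begin{itemize}\itemsep 0pt
\item a \emph{surface core} if all attachments have size at most three and $\eg(R(A,B))\le k$;
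\item a \emph{bipartite core} if all attachments have size at most one and $G[B]$ is bipartite.
\end{itemize}
\end{definition}

If $A$ is a balanced separator of size at most $c$, then $(A,\emptyset)$ is a surface core. We call $G$ \emph{robust} if it has no such separator. We first prove that robust graphs also have cores.

\begin{lemma}\label{lem:exists}
A robust graph $G\in\cM_k$ has either a surface core $(A,X)$ with $|A|\le 4k$, or a bipartite core $(A,B)$ in which $B$ is a block of $G-A$. If $G\in\cS_k$, it has a core of the first kind.
\end{lemma}

\begin{proof}
Take a bag $X_0$ of the decomposition that is a balanced separator, and let $A_0$ be its set of deleted vertices. The neighbors of any component of $G-X_0$ all lie in the intersection of $X_0$ with a single adjacent bag.

\emph{Suppose that $X_0$ is a bipartite bag.} The blocks of $G-A_0$, including bridges and isolated vertices, are the bags of a tree decomposition of $G-A_0$. Hence there is a block $B$ for which $A_0\cup B$ is a balanced separator. Its attachments have size at most one, and by robustness $|B|>2$, so it is 2-connected. Suppose that $B$ meets a component $K$ of $G-X_0$, and let $Y$ be the set of neighbors of $K$ outside $A_0$. Since $|Y|\le1$, we have $B\subseteq K\cup Y$. Each component of $G-A_0-Y$ then either equals $K$ or avoids $B$, and in both cases it is light. This contradicts robustness. So $B\subseteq X_0\setminus A_0$, and $(A_0,B)$ is a bipartite core.

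\emph{Suppose that $X_0$ is a surface bag.} For disjoint sets $A$ and $X$, let $\tau(A,X)$ be the graph obtained from $G[X]$ by turning every attachment into a clique. Consider the pairs for which $A\cup X$ is a balanced separator and $\tau=\tau(A,X)$ satisfies
\[
\eg(\tau)\le k\qquad\text{and}\qquad |A|+3\eg(\tau)\le4k .
\]
The pair $(A_0,X_0\setminus A_0)$ qualifies. Choose a qualifying pair with $|X|$ minimum.

We claim that $\tau-Y$ is connected for every clique $Y$ of $\tau$ with $0\le|Y|\le3$. By robustness, $G-A-Y$ has a heavy component $H$. Put $X'=Y\cup(X\cap H)$. A component of $G-A-X'$ is either a component of $G-A-X$ inside $H$, or a light component of $G-A-Y$, whose attachment lies in the clique $Y$. Thus $A\cup X'$ is a balanced separator and $\tau(A,X')$ is a subgraph of $\tau$. By minimality $X'=X$, so $X\setminus Y\subseteq H$. A path in $H$ between two vertices of $X$ gives a walk in $\tau-Y$, which proves the claim.

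Embed $\tau$ in a surface of Euler genus $\eg(\tau)$, and let $Y$ be a triangle of $\tau$. If this triangle does not separate the surface, then cutting along it and capping the holes shows that $\eg(\tau-Y)<\eg(\tau)$. As $\tau(A\cup Y,X\setminus Y)=\tau-Y$, this contradicts minimality. So the triangle separates the surface into two sides. Since $\tau-Y$ is connected, one side contains no vertex, and therefore no edge. Thus every triangle of $\tau$ bounds a face.

If $\tau$ contained a $K_4$, the three edges of this $K_4$ at each of its vertices would be pairwise consecutive around that vertex. All four vertices would have degree three, and so the connected graph $\tau$ would equal $K_4$. Then $|A\cup X|\le 4k+4$, contrary to robustness. Hence all attachments have size at most three. We can draw $v_N$ inside the face bounded by $N$ if $|N|=3$, alongside the edge $N$ if $|N|=2$, and without obstruction if $|N|\le1$. Therefore $\eg(R(A,X))\le k$.
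\end{proof}

We next replace the unknown set $X$ by one that we can compute. Until the end of Lemma~\ref{lem:canon}, let $G$ be robust, fix $A$ with $|A|\le4k$, and work in $G'=G-A$. Here $N(K)$ denotes the set of vertices of $G'$ outside $K$ that have a neighbor in $K$.

\begin{definition}
A \emph{piece} is a nonempty, light, connected vertex set $K$ of $G'$ with $|N(K)|\le3$. It is \emph{maximal} if no other piece contains it. The \emph{canonical center} $B_A$ consists of the vertices of $G'$ that lie in no piece, together with the vertices of $N(K)$ for all maximal pieces $K$.
\end{definition}

Any union of at most three pieces is light. Indeed, deleting their at most nine neighbors from $G'$ leaves a heavy component, by robustness. If this component met one of the pieces it would lie inside that piece, which is impossible. In particular, such a union is a piece whenever it is connected and has at most three neighbors.

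\begin{lemma}\label{lem:cross}
Let $K$ be a maximal piece, let $J$ be a piece, and let $s\in J\cap N(K)$. Then $N(J)$ has three vertices, and they can be named $y,y_1,y_2$ so that the neighbors of each component of $J-s$ lie in $\{s,y\}$ or in $\{s,y_1,y_2\}$. Moreover, no other piece has the same neighbors as $J$.
\end{lemma}

\begin{proof}
The set $K\cup J$ is connected and properly contains $K$, so it has at least four neighbors. In particular $K\not\subseteq J$. As $K$ is connected and contains a neighbor of $s$, it contains a vertex $y\in N(J)$. Now
\[
N(K\cup J)=(N(K)\setminus J)\cup(N(J)\setminus K),
\]
and each set on the right has at most two elements. So these sets are disjoint and have exactly two elements each. It follows that $N(K)\cap J=\{s\}$, and that $N(J)=\{y,y_1,y_2\}$ with $y_1,y_2\notin K\cup N(K)$.

A component of $J-s$ has all its neighbors in $\{s,y,y_1,y_2\}$, and it avoids $N(K)$. If it lies inside $K$, it is not adjacent to $y_1$ or $y_2$. Otherwise it is disjoint from $K\cup N(K)$, and is not adjacent to $y$.

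Suppose that $J'\neq J$ is a piece with $N(J')=N(J)$. Then $J$ and $J'$ are different components of $G'-N(J)$. Since $J'$ is adjacent to $y$, it meets $K\cup N(K)$. Since it is adjacent to $y_1$, it is not contained in $K$. So it contains a vertex $s'\in N(K)$, and $s'\ne s$. The connected set $K\cup J\cup J'$ then has no neighbors other than $y_1$, $y_2$ and the third vertex of $N(K)$. It is therefore a piece, contradicting the maximality of $K$.
\end{proof}

\begin{lemma}\label{lem:canon}
If $(A,X)$ is a surface core for some set $X$, then $(A,B_A)$ is a surface core.
\end{lemma}

\begin{proof}
Write $B=B_A$. By definition, a vertex of $B$ that lies in a piece is a neighbor of some maximal piece, so Lemma~\ref{lem:cross} applies to it.

\emph{Every component $C$ of $G'-B$ is a piece.} A vertex of $C$ lies in some maximal piece $K$, and $C$ avoids $N(K)$, so $C\subseteq K$. Let $J$ be a smallest piece containing $C$. If $J\ne C$, then $J$ contains a vertex $s\in N(C)\subseteq B$. By Lemma~\ref{lem:cross}, the component of $J-s$ containing $C$ is a smaller piece, a contradiction.

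It remains to bound the genus. Choose $X$ as large as possible such that $(A,X)$ is a surface core.

\emph{We have $B\subseteq X$.} Otherwise some $s\in B$ lies in a component $J$ of $G'-X$, which is a piece. By Lemma~\ref{lem:cross}, the components of $J-s$ are pieces, and $J$ is the only component of $G'-X$ with attachment $\{y,y_1,y_2\}$. In an embedding of $R(A,X)$, rename the vertex representing this attachment as $s$. Its three edges include all edges of $G'$ between $s$ and $X$. Each component of $J-s$ is adjacent to $s$, so the new attachments are among
\[
\{s\},\quad\{s,y\},\quad\{s,y_1\},\quad\{s,y_2\},\quad\{s,y_1,y_2\}.
\]
Vertices for the first four can be drawn next to $s$ or alongside its edges. A vertex for the last can be drawn in the corner between $sy_1$ and $sy_2$, which are consecutive because $s$ has degree three. Thus $(A,X\cup\{s\})$ is a surface core, contradicting the choice of $X$.

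\emph{The skeleton $R(A,B)$ is a minor of $R(A,X)$.} Each vertex of $B$ is its own branch set. For each attachment $N$ of $(A,B)$, choose one component $C$ of $G'-B$ with $N(C)=N$. If $C$ avoids $X$, it is also a component of $G'-X$, and we use the vertex $v_N$ of $R(A,X)$ as the branch set. Otherwise we use $C\cap X$ together with all vertices $v_{N'}$ of $R(A,X)$ for which $N'$ meets $C$. This set is connected and adjacent to all of $N$, because every component of $G'-X$ inside $C$ has a neighbor in $C\cap X$. If $N'$ meets $C$, then the components with attachment $N'$ lie in $C$, so $N'\subseteq C\cup B$ and $N'\not\subseteq B$. Hence the branch sets are disjoint, and $\eg(R(A,B))\le k$.
\end{proof}

\begin{lemma}\label{lem:core}
For fixed $k$, given $G\in\cM_k$ and $W$, we can find a core in NC. If $G\in\cS_k$, we can find a surface core.
\end{lemma}

\begin{proof}
For all sets $A$ with $|A|\le c$ in parallel, try as $B$ the empty set, each block of $G-A$, and $B_A$. To compute $B_A$, note that every piece is a component of $G-A-Y$ for some $|Y|\le3$. So there are $O(n^4)$ pieces, and we can list them and compare them by inclusion. Testing a candidate requires only computations of components, bipartiteness and bounded genus, all of which are in NC. If $G$ is not robust, a candidate with $B=\emptyset$ succeeds. Otherwise one succeeds by Lemmas~\ref{lem:exists} and~\ref{lem:canon}. We return a surface core whenever we find one.
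\end{proof}

\section{Counting Algorithm}\label{sec:count}

The following lemma is a parallel form of the theorems of~\cite{GL,Tes}. We include a proof in order to cover non-orientable surfaces.

\begin{lemma}\label{lem:surface}
For fixed $k$, we can compute $Z(G)$ in NC for graphs with $\eg(G)\le k$.
\end{lemma}

\begin{proof}
We may assume that $G$ is connected and has an even number of vertices. Embed it, choose a spanning tree, and let $D$ be a thin disc around the tree. Define a symmetric matrix $Q$ over $\mathbb F_2$, indexed by the edges, as follows. Rows and columns of tree edges are zero. For distinct non-tree edges, $Q(e,f)=1$ if their ends alternate around $D$. For a non-tree edge, $Q(e,e)=1$ if its fundamental cycle is one-sided. This matrix can be computed by an Euler tour of the tree. Its entries are the mod 2 intersection numbers of the fundamental cycles, so its rank is at most $k$. Call the row of an edge its \emph{type}. There are at most $2^k$ types, and $Q(e,f)$ depends only on the types of $e$ and $f$.

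Copy $D$ into the plane and complete the non-tree edges outside it. In this drawing, distinct edges $e,f$ cross $Q(e,f)$ times modulo two. In a second drawing, place the vertices in convex position in the order $1,\dots,n$, and let $\chi(e,f)$ be the number of crossings of the straight edges $e,f$. For a perfect matching $M$, write $Q(M)$ and $\chi(M)$ for the sums over unordered pairs of its edges. The sign of $M$ in the Pfaffian is $(-1)^{\chi(M)}$.

The crossing parities of disjoint edges in two plane drawings of a graph differ by moves that pass an edge over a vertex~\cite{Tut}. That is, there are bits $x(e,v)$ with
\[
\chi(e,f)+Q(e,f)\equiv\sum_{v\in f}x(e,v)+\sum_{v\in e}x(f,v)\pmod 2
\]
for all disjoint edges $e,f$. We can solve this linear system in NC~\cite{BGH,Mul}. Summing over the pairs in a perfect matching gives $\chi(M)+Q(M)\equiv\sum_{e\in M}\ell(e)$, where $\ell(e)=\sum_{v\notin e}x(e,v)$.

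Introduce a variable $t_\theta$ for each type $\theta$. Form the skew-symmetric matrix whose entry above the diagonal for an edge $e$ of type $\theta$ is $(-1)^{\ell(e)}w(e)t_\theta$. In its Pfaffian, $M$ has sign $(-1)^{Q(M)}$, which is determined by the monomial of $M$. So $Z(G)$ is the sum of the absolute values of the coefficients. There are boundedly many variables, so the coefficients can be interpolated from polynomially many numerical Pfaffians, each computable in NC~\cite{MSV}.
\end{proof}

Our algorithm solves subproblems $(G,T)$, where $G$ is a subgraph of the input and $T\subseteq V(G)$ is a set of terminals. The \emph{table} of a subproblem lists $Z(G-S)$ for all $S\subseteq T$. In this section $N_G(K)$ denotes the set of all neighbors of $K$, including apices. Put $d=c+3$. Starting at depth zero with the input graph and $T=\emptyset$, we proceed as follows.

\begin{enumerate}
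\item If $G$ has at most $4d$ vertices, compute its table by brute force.
\item Otherwise, let $W=T$ if the depth is odd and $T\neq\emptyset$, and let $W=V(G)$ in all other cases. Find a surface core $(A,B)$ by Lemma~\ref{lem:core}.
\item For each component $K$ of $G-A-B$, let $G_K$ have the vertex set $K\cup N_G(K)$ and all edges with at least one end in $K$. Let $T_K=(T\cap K)\cup N_G(K)$. Solve the subproblems $(G_K,T_K)$ in parallel.
\item Combine their tables into the table of $(G,T)$, as described in Lemma~\ref{lem:combine}.
\end{enumerate}

\begin{lemma}\label{lem:depth}
The recursion has depth $O(\log n)$ and polynomially many subproblems, each with at most $4d$ terminals.
\end{lemma}

\begin{proof}
We always have $|N_G(K)|\le d$. At even depth, a subproblem with $p>4d$ vertices has children with at most $p/2+d\le 3p/4$ vertices. At odd depth the number of vertices does not increase. This bounds the depth.

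A subproblem with $t$ terminals has children with at most $t+d$ terminals if its depth is even, and at most $t/2+d$ if its depth is odd. By induction there are at most $3d$ terminals at even depths and $4d$ at odd depths.

The subproblems at any one depth are edge-disjoint, and a child without edges is a single vertex. So each depth has at most $n^2$ subproblems that recurse, each with at most $n$ children.
\end{proof}

\begin{lemma}\label{lem:combine}
The table of $(G,T)$ can be computed in NC from the tables of its children.
\end{lemma}

\begin{proof}
We treat all $S\subseteq T$ in parallel. Put $A'=A\setminus S$ and $B'=B\setminus S$. For a component $K$ and a set $Y\subseteq A'\cup B'$, let $z_K(Y)$ be the total weight of the matchings of $G_K$ that cover exactly $(K\setminus S)\cup Y$. This is zero unless $Y\subseteq N_G(K)$, in which case it is the table entry of $G_K$ for the set
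\begin{equation}\label{eq:child}
(S\cap K)\cup(N_G(K)\setminus Y).
\end{equation}

For each attachment $N$ and each $Y\subseteq A'\cup(N\cap B')$, define
\[
z_N(Y)=\sum\prod_K z_K(Y_K).
\]
The product is over the components with attachment $N$, and the sum is over all ways of distributing the elements of $Y$ into disjoint sets $Y_K$. This is an iterated convolution of functions on a domain of bounded size. The convolution is associative, so we evaluate it along a balanced binary tree.

A \emph{routing} $\rho$ consists of a matching $F$ of $G[A'\cup B']$, each of whose edges meets $A'$, and a distribution of the other vertices of $A'$ into disjoint sets $A_N$ indexed by the attachments. There are $n^{O(c)}$ routings, and we process them in parallel. Let $B''=B'\setminus V(F)$, and define
\[
f_N(U)=z_N(A_N\cup U)\qquad\text{for }U\subseteq N\cap B''.
\]
If some $f_N$ is identically zero, discard $\rho$. Otherwise each $f_N$ is a signature, because a matching covers an even number of vertices. Let $\Gamma_N$ mimic it with scale $\lambda_N$, as in Lemma~\ref{lem:mimic}. Let $G_\rho$ be the union of $G[B'']$ and the networks $\Gamma_N$, with their new vertices kept distinct. Then
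\begin{equation}\label{eq:main}
Z(G-S)=\sum_\rho\Bigl(\prod_{e\in F}w(e)\Bigr)\Bigl(\prod_N\lambda_N\Bigr)Z(G_\rho).
\end{equation}
To see this, classify each perfect matching of $G-S$ by its routing and by the sets $U_N\subseteq B''$ that it matches into components with attachment $N$. The matchings in one class have total weight
\[
\Bigl(\prod_{e\in F}w(e)\Bigr)\Bigl(\prod_Nf_N(U_N)\Bigr)\,Z\Bigl(G[B'']-\bigcup_NU_N\Bigr).
\]
Classifying the perfect matchings of $G_\rho$ by the terminals $U_N$ that each network covers gives the same terms on the right side of~\eqref{eq:main}.

In an embedding of the skeleton, $v_N$ and its edges lie in a thin disc that meets the rest of the skeleton only in $N$, on the boundary of the disc. These discs can be chosen with disjoint interiors. Three terminals have only one cyclic order up to reflection, so $\Gamma_N$ can be drawn in the disc of $v_N$. Hence $\eg(G_\rho)\le k$, and Lemma~\ref{lem:surface} evaluates every term of~\eqref{eq:main}.
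\end{proof}

\begin{theorem}\label{thm:count}
For every fixed $k$, we can compute $Z(G)$ in NC for graphs $G\in\cS_k$ with nonnegative integer weights given in binary.
\end{theorem}

\begin{proof}
Every subproblem is a subgraph of the input, so it belongs to $\cS_k$ and has a surface core. By Lemmas~\ref{lem:core}, \ref{lem:depth} and~\ref{lem:combine}, the recursion takes logarithmically many NC rounds. Each table entry, and each value $z_N(Y)$, is the value of $Z$ on a subgraph of the input. It is therefore an integer with polynomially many bits, regardless of the depth. The weights in the networks are ratios of two such integers.
\end{proof}

\begin{corollary}\label{cor:dich}
If a minor-closed family omits some shallow-vortex minor, then we can count the perfect matchings of its graphs in NC. Given polynomially bounded integer edge costs, we can also count those of each total cost. In every other minor-closed family, counting perfect matchings is \#P-complete.
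\end{corollary}

\begin{proof}
Apply Theorems~\ref{thm:TW} and~\ref{thm:count}. For costs $\omega$, first add a constant to make them nonnegative. Then evaluate $Z$ with $w(e)=x^{\omega(e)}$ at polynomially many positive integers $x$, and interpolate.
\end{proof}

\section{Minimum Weight Perfect Matching Algorithm}

In this section edge weights are polynomially bounded integers, and the weight of a matching is their sum. Adding a constant to all weights, or negating them, lets us pass between the usual forms of the problem. We need two published results.
\begin{itemize}
\item If, for a minor-closed family, one can decide in NC whether a perfect matching of weight at most a given bound exists, then one can find a minimum weight perfect matching in that family in NC~\cite{AV2}. By Lemma~\ref{lem:surface} and the interpolation in Corollary~\ref{cor:dich}, this applies to the graphs of Euler genus at most $k$.
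\item A minimum weight perfect matching in a bipartite graph can be found in NC~\cite{CGGRT}.
\end{itemize}

\begin{theorem}\label{thm:search}
For every fixed $k$, given a graph in $\cM_k$ with polynomially bounded integer edge weights, we can in NC find a minimum weight perfect matching or report that no perfect matching exists. In particular, this holds for the $H$-minor-free graphs whenever $H$ is a shallow-vortex minor, and so for the $K_7$-minor-free graphs.
\end{theorem}

\begin{proof}
Run the algorithm of Section~\ref{sec:count} over the $(\min,+)$ semiring, allowing cores of either kind. Now $Z$ is the minimum weight of a perfect matching, $\infty$ plays the role of zero, and division becomes subtraction. Lemma~\ref{lem:mimic} and equation~\eqref{eq:main} remain valid, since their proofs use only sums, products and division by a nonzero element. Of several parallel edges we keep a lightest one, and remember where it came from. Lemma~\ref{lem:depth} is unchanged.

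For a surface core, $\eg(G_\rho)\le k$ as before. For a bipartite core, $G_\rho$ is obtained from a bipartite graph by adding pendant edges, so it is bipartite. Each finite weight in $G_\rho$ is an input weight, zero, or a difference of weights of two matchings of the input, so it is polynomially bounded. The two results above therefore compute $Z(G_\rho)$, and an optimal matching when there is one. We record a choice attaining every minimum in~\eqref{eq:main} and in the convolution trees.

If the value at the root is finite, we recover a matching from the top down. Each subproblem receives one set $S$, with $S=\emptyset$ at the root, and must produce an optimal perfect matching of $G-S$. At a leaf we use brute force. Elsewhere we take the recorded routing and the recorded matching of $G_\rho$. We output $F$ and the matched edges that come from $G[B'']$. The other matched edges determine the set $U_N$ covered by each network. Tracing the value $z_N(A_N\cup U_N)$ down its convolution tree gives a set $Y_K$ for each component $K$, and we pass the set~\eqref{eq:child}, with $Y=Y_K$, to that child. The resulting edges cover each vertex of $G-S$ once, and their weight is the minimum in~\eqref{eq:main}. This pass also takes logarithmically many NC rounds. The last sentence of the theorem follows from Theorem~\ref{thm:TW}.
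\end{proof}

\section{Augmenting Paths in General Graphs}

We now drop all structural assumptions. Recall that $\mathrm{AC}^1\subseteq\mathrm{NC}^2$ is the class of problems solved by uniform circuits of polynomial size, logarithmic depth and unbounded fan-in.

Let $M$ be a matching that covers all vertices of $G$ except one vertex $r$. Write $\bar v$ for the mate of $v$, and let $\bar r$ be a symbol equal to nothing else. Let $D$ be the set of vertices reachable from $r$ by an alternating path of even length. By the Gallai--Edmonds theorem~\cite{LP}, each component of $G[D]$ has exactly one vertex, its \emph{base}, that is not matched within the component. Moreover, each vertex outside $D$ with a neighbor in $D$ is matched to a base.

Let $\beta(v)$ be the base of the component containing $v$ if $v\in D$, and let $\beta(v)=\bot$ otherwise. Thus $\beta(r)=r$. Write $a\to b$ if $b\ne r$ and $a\bar b$ is an edge outside $M$. Then
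\begin{equation}\label{eq:base}
a\in D\ \text{ and }\ a\to b\quad\Longrightarrow\quad b=\overline{\beta(a)}\ \text{ or }\ \beta(b)\in\{\beta(a),b\}.
\end{equation}
Indeed, if $\bar b\notin D$, then $b$ is a base. If $\bar b\in D$, then $\bar b$ lies in the component of $a$, and either it is the base or its mate $b$ lies in that component too.

\begin{definition}
For vertices $a,b$ and labels $x,y\in V(G)\cup\{\bot\}$, let $P_0(a,x,b,y)$ be true when $x\notin\{y,\bot\}$ and either $a=b$, or $a\to b$ with $b\notin\{\bar x,y\}$. Let
\[
P_{j+1}(a,x,b,y)=\bigvee_{m\in V(G)}\ \bigwedge_{z\in V(G)\cup\{\bot\}}\bigl(P_j(a,x,m,z)\vee P_j(m,z,b,y)\bigr).
\]
\end{definition}

\begin{lemma}\label{lem:double}
If $2^j\ge |V(G)|$, then $q\in D$ if and only if $P_j(r,r,q,\bot)$ is true.
\end{lemma}

\begin{proof}
First, $P_j(a,\beta(a),b,\beta(b))$ is false for all $a,b,j$. For $j=0$ this follows from~\eqref{eq:base}. For the inductive step, answer each choice of $m$ with $z=\beta(m)$. In particular, $P_j(r,r,q,\bot)$ is false when $q\notin D$.

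Call a walk along the arcs $\to$ \emph{regular} if it does not contain both a vertex and its mate. If $q\in D$, every second vertex of an even alternating path gives a regular walk from $r$ to $q$. So it suffices to prove the following statement. Suppose that $x\notin\{y,\bot\}$, and that some regular walk from $a$ to $b$ has at most $2^j$ arcs and avoids $\bar x$ and $y$ after its first vertex. Then $P_j(a,x,b,y)$ is true.

For $j=0$ this is the definition. For $j>0$, split the walk at a vertex $m$ into two halves with at most $2^{j-1}$ arcs each, and consider any label $z$.
\begin{itemize}\itemsep 0pt
\item If $z=x$, the second half proves $P_{j-1}(m,z,b,y)$.
\item If $z\in\{y,\bot\}$, the first half proves $P_{j-1}(a,x,m,z)$.
\item Otherwise, if $\bar z$ is not on the walk, the second half proves $P_{j-1}(m,z,b,y)$. If $\bar z$ is on the walk, then $z$ is not, and the first half proves $P_{j-1}(a,x,m,z)$.\qedhere
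\end{itemize}
\end{proof}

\begin{theorem}\label{thm:aug}
Given an arbitrary graph and a matching in it, we can decide in $\mathrm{AC}^1$ whether the matching is maximum. We can decide in NC whether an arbitrary graph has exactly one perfect matching.
\end{theorem}

\begin{proof}
For every two distinct uncovered vertices $r,t$ in parallel, delete the other uncovered vertices, and add a new vertex $q$ that is adjacent only to $t$ and matched to it. There is an augmenting path from $r$ to $t$ in the original graph if and only if $q\in D$ in the new one. Lemma~\ref{lem:double} decides this with logarithmically many layers of $O(n^4)$ predicates, each computed in constant depth from the previous layer. A matching is maximum exactly when it has no augmenting path.

For uniqueness, form the skew-symmetric matrix with entry $1$ above the diagonal for each edge. As in~\cite{RV}, if the perfect matching is unique, then this matrix has Pfaffian $\pm1$, and an edge $uv$ belongs to the matching exactly when the $(u,v)$ entry of the inverse is nonzero. This is because that entry is, up to sign, the Pfaffian of the submatrix for $G-u-v$. We compute this candidate set $M$ in NC, and reject if the matrix is singular or $M$ is not a perfect matching. Otherwise $M$ is the only perfect matching if and only if, for every $e\in M$, the matching $M-e$ is maximum in the graph with the edge $e$ removed.
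\end{proof}

\section{Discussion and Open Problems}

Corollary~\ref{cor:dich} classifies the parallel complexity of counting in minor-closed families. The search problem is not settled, and several questions remain.

\begin{itemize}
\item Is perfect matching in NC for every proper minor-closed family? The missing ingredient is the vortex. By Theorem~\ref{thm:TW}, an algorithm for it cannot rely on counting the matchings, as ours does, unless \#P has polynomial-time algorithms.
\item Can an augmenting path in a general graph be found in NC? Theorem~\ref{thm:aug} only detects one. To place general matching in NC by this route, one would also need to find many disjoint augmenting paths at once.
\item Is maximum matching in NC for the families $\cS_k$? We do not know this even for planar graphs.
\item Eppstein and Vazirani also computed maximum flows with arbitrary capacities in one-crossing-minor-free graphs. We have not extended that result. Since the source and sink may be apices, an extension to $\cS_k$ would have to solve planar flow with many sources and sinks.
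\end{itemize}

\end{document}
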